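\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[left=2.7cm,right=2.7cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\setlist{nosep}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Ric}{{\mathrm{Ric}}}
\newcommand{\Rm}{{\mathrm{Rm}}}
\newcommand{\Id}{{\mathrm{Id}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Convergence of Hypersymplectic Flow with Bounded Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hypersymplectic flow on a closed $4$-manifold $X$ is the $G_2$-Laplacian flow on $X\times\mathbb T^3$.
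We prove that it converges smoothly to a hyperk\"ahler triple whenever its torsion stays bounded.
Nothing is assumed about symmetry, diameter, injectivity radius or the full curvature tensor.
The main step excludes collapsing at infinite time, by means of a moment map built from shortest geodesic loops.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of the $G_2$-Laplacian flow under a torsion bound.
Lotay--Wei \cite{LW17} asked whether such a bound rules out finite-time singularities.
Entropy methods for this setting were developed by Chen \cite{Che18} and by He--Yan \cite{HY26a,HY26b}, who obtained forward and backward pseudolocality.
The purpose of the flow, however, is to find torsion-free structures, and this requires control as $t\to\infty$.
The entropy estimates hold below a scale fixed by the torsion bound, so they allow the flow to collapse over a long time.
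We show that for the hypersymplectic flow no such degeneration occurs, and a torsion bound alone forces convergence.

\subsection{Hypersymplectic flow}
Let $X$ be a closed connected oriented $4$-manifold.
A triple $\omega=(\omega_1,\omega_2,\omega_3)$ of closed $2$-forms is \emph{hypersymplectic} if the matrix $(\omega_a\wedge\omega_b)$ is positive definite everywhere.
It determines a metric $g$, with volume form $\mu$, and a matrix-valued function $Q$ by
\begin{equation*}
	\Lambda^+_g=\langle\omega_1,\omega_2,\omega_3\rangle,\qquad
	\omega_a\wedge\omega_b=2Q_{ab}\,\mu,\qquad \det Q=1.
\end{equation*}
We call $\omega$ \emph{hyperk\"ahler} if $Q$ is constant; then $\omega$ is parallel and $g$ is a hyperk\"ahler metric.
The form $\varphi=dt^{123}-\sum_a dt^a\wedge\omega_a$ is a closed $G_2$-structure on $M=X\times\mathbb T^3$.
Fine--Yao \cite{FY18} showed that its Laplacian flow descends to the \emph{hypersymplectic flow}
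\begin{equation*}
	\partial_t\omega=d\tau,\qquad \tau:=Q\,d^*(Q^{-1}\omega).
\end{equation*}
We measure the torsion by $\cT:=Q^{ab}\langle\tau_a,\tau_b\rangle=2|T_\varphi|^2$.
The scalar curvature of $M$ is $-\frac12\cT$.

Donaldson \cite{Don06} conjectured that every hypersymplectic triple can be deformed to a hyperk\"ahler one within its cohomology class, and the flow was designed to carry out this deformation canonically.
A proof of Donaldson's conjecture has recently appeared in \cite{OAI26}; we do not use it.
Fine--Yao \cite{FY18} proved that the flow extends past any finite time up to which $\cT$ is bounded.
Convergence is known near a hyperk\"ahler triple \cite{LW19}, for certain $\mathbb T^3$-invariant triples on $\mathbb T^4$ \cite{HWY18,FHY25a}, and for K\"ahler initial data \cite{PS22}.
For general data, Fine--Yao \cite{FY19} proved convergence assuming long-time existence and further strong hypotheses.\footnote{A footnote in \cite{HY26b} refers to another recent work on convergence of the hypersymplectic flow. We have not seen that work, and there may be some overlap with it.}

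\subsection{Structure of the paper}
The results are stated in \S\ref{sec:results} and the argument is outlined in \S\ref{sec:ideas}.
Section \ref{sec:estimates} contains the estimates on $Q$ and on the periods of $\omega$.
Section \ref{sec:limits} treats noncollapsed limits, and Section \ref{sec:collapse} excludes collapsing.
The proofs are completed in Section \ref{sec:proof}.
Appendix \ref{sec:prelim} states the formulas and theorems that we quote.

\subsection{Statement of main results}\label{sec:results}
\begin{Theorem}[Convergence]\label{thm:main}
	Let $(\omega(t))_{t\in[0,T)}$ be a maximal hypersymplectic flow on a closed $4$-manifold $X$.
	Suppose
	\begin{equation*}
		\sup_{X\times[0,T)}\cT<\infty.
	\end{equation*}
	Then $T=\infty$, and $\omega(t)$ converges in $C^\infty$ to a hyperk\"ahler triple cohomologous to $\omega(0)$.
\end{Theorem}

The assertion $T=\infty$ is due to Fine--Yao; the convergence is new.
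A convergent flow has bounded torsion, so the hypothesis is also necessary.
Thus convergence of the flow is \emph{equivalent} to a lower bound on the scalar curvature of $M$.
We do not prove that this bound always holds.

It is in fact enough to control $dQ$ along one sequence of times.
\begin{Theorem}[Dichotomy]\label{thm:dichotomy}
	For every maximal hypersymplectic flow $(\omega(t))_{t\in[0,T)}$ on a closed $4$-manifold, either the conclusion of Theorem \ref{thm:main} holds, or
	$\lim_{t\to T}\max_X|dQ|=\infty$.
\end{Theorem}

Both theorems follow from a result whose hypotheses concern only the initial triple.
\begin{Theorem}[Energy gap]\label{thm:gap}
	For every closed $4$-manifold $X$, class $\mathfrak c\in H^2(X;\R)^3$ and $K\geq1$, there exists $\epsilon(X,\mathfrak c,K)>0$ with the following property.

	Let $\omega$ be a hypersymplectic triple in the class $\mathfrak c$ such that
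	\begin{equation*}
		Q\leq K,\qquad |dQ|\leq K,\qquad \int_X\cT\mu\leq\epsilon.
	\end{equation*}
	Then the flow starting at $\omega$ exists for all time and converges in $C^\infty$ to a hyperk\"ahler triple.
\end{Theorem}

\subsection{Main ideas}\label{sec:ideas}
The maximum principle bounds $Q$ for all time.
The volume is bounded in terms of $[\omega]$ and grows at the rate $\frac13\int\cT\mu$.
Hence, if the torsion is bounded, suitable late time-slices are almost hyperk\"ahler in the $L^2$ sense.
We have to extract a compact limit from them.

Backward pseudolocality \cite{HY26b} lets us take smooth rescaled limits of single time-slices.
Since $[\omega]$ is fixed, every limit at a small scale carries an \emph{exact} triple.
As in \cite{FY18}, this excludes ALE bubbles.
A single noncollapsed ball of definite radius then gives a compact limit.

The difficulty is that the slices might collapse everywhere.
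This cannot be excluded locally, because $\R^3\times S^1$ and Taub--NUT space are exact.
Collapsing of this kind does occur on the K3 surface when the class is allowed to vary \cite{Fos19}.
We show that, away from finitely many bubbles, each point lies on a unique shortest geodesic loop.
Integrating $\omega$ along these loops gives an $\R^3$-valued $1$-form which is exactly closed, although there is no symmetry.
Its periods are periods of $\omega$ on tori of self-intersection zero, so they form a uniformly discrete group $\Gamma\subset\R^3$.
We obtain a submersion to $\R^3/\Gamma$.
By openness its image misses only a few tiny balls, while collapsing forces the image to have tiny measure.
This is a contradiction.

Short geodesic loops were used by Minerbe \cite{Min10} to construct circle fibrations on gravitational instantons.
For a genuine circle action our map is the moment map, which was used in \cite{FHY25b} to prove Donaldson's conjecture in that case.
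For exactly hyperk\"ahler metrics on K3, Liu \cite{Liu23} gave a geometric proof that bounded periods prevent collapsing.
In our situation neither the diameter nor the pointwise Ricci curvature is controlled.

\subsection{Notation and convention}
\begin{itemize}
	\item (Indices). The letters $a,b$ range over $\{1,2,3\}$, and $i$ labels sequences.
	\item (Norms). The space of positive matrices has the nonpositively curved metric $\Tr(Q^{-1}AQ^{-1}B)$. We use it to define $|dQ|$ and the Hessian $\hat\nabla dQ$. By $Q\leq K$ we mean that all eigenvalues are at most $K$; they are then at least $K^{-2}$.
	\item (Symmetries). The flow commutes with $\omega\mapsto A\omega$ for constant $A\in\mathrm{SL}(3,\R)$. This preserves $g$, $\cT$ and $|dQ|$, so we may assume $Q=\Id$ at any given point. The triple $r^{-2}\omega$ has metric $r^{-2}g$ and the same $Q$.
	\item (Curvature). $\Rm$, $\Ric$ and $R$ refer to $X$. The curvature of $M$ is $\Rm_M$, and $|\Rm_M|$ is a function on $X$. We set $E:=\partial_tg+2\Ric$ and $\square:=\partial_t-\Delta$.
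	\item (Balls). $B(x,r)$ is a metric ball and $|B(x,r)|$ is its volume. $B^3(r)$ is a ball about $0\in\R^3$.
	\item (Periods). The period of $\omega$ on $\sigma\in H_2(X;\Z)$ is $\omega(\sigma):=\int_\sigma\omega\in\R^3$.
	\item (Convergence). Convergence of pointed manifolds with triples is smooth Cheeger--Gromov convergence of the metrics and the triples.
\end{itemize}

\section{Estimates on \texorpdfstring{$Q$}{Q} and on periods}\label{sec:estimates}
We begin with a bound on $Q$ that needs no hypothesis on the torsion.

\begin{Lemma}\label{lem:Q}
	If $Q\leq K$ at time $0$, then $Q\leq K$ for as long as the flow exists.
\end{Lemma}
\begin{proof}
	Fix $\xi\in\R^3\setminus\{0\}$.
	By the maximum principle, it suffices to show that $\partial_tQ(\xi,\xi)\leq0$ at any spatial maximum of $Q(\xi,\xi)$.
	We may assume that $Q=\Id$ at that point and that $\xi$ is a multiple of the first basis vector.
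	Then $dQ_{11}=0$ and $\Delta Q_{11}\leq0$ there.

	At this point the operators $I_a\beta:=*(\beta\wedge\omega_a)$ on $1$-forms are anticommuting isometries with $I_a^2=-1$.
	By \eqref{eq:tau}, $\tau_a=\sum_bI_b\,dQ_{ab}$.
	Since $dQ$ is symmetric and trace-free,
	\begin{equation*}
		\sum_aI_a\tau_a=-\sum_adQ_{aa}=0.
	\end{equation*}
	Hence $|\tau_1|\leq|\tau_2|+|\tau_3|$, which gives $\cT\geq\frac32|\tau_1|^2$.
	Also $|\tau_1|^2\leq2(|dQ_{12}|^2+|dQ_{13}|^2)$, because $dQ_{11}=0$.
	Now \eqref{eq:Q} yields
	\begin{equation*}
		\partial_tQ_{11}\leq-|dQ_{12}|^2-|dQ_{13}|^2+|\tau_1|^2-\tfrac13\cT
		\leq-|dQ_{12}|^2-|dQ_{13}|^2+\tfrac12|\tau_1|^2\leq0.\qedhere
	\end{equation*}
\end{proof}

The number $V:=\frac13\int_X\Tr Q\,\mu=\frac16\sum_a\int_X\omega_a^2$ depends only on $[\omega]$.
Since $\Tr Q\geq3$ and $\partial_t\mu=\frac13\cT\mu$, we have
\begin{equation}\label{eq:volume}
	\int_X\mu\leq V,\qquad \int_0^T\!\!\int_X\cT\mu\,dt\leq3V.
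\end{equation}
Differentiating $V$ along the flow and using \eqref{eq:Q} gives
$\int_X\sum_aQ^{bc}\langle dQ_{ab},dQ_{ca}\rangle\mu=\int_X\sum_a|\tau_a|^2\mu$.
So every hypersymplectic triple on $X$ with $Q\leq K$ satisfies
\begin{equation}\label{eq:dQ-by-T}
	\int_X|dQ|^2\mu\leq C(K)\int_X\cT\mu.
\end{equation}

The next inequalities are essentially contained in \cite{FY18}.
We include the short derivation.
\begin{Lemma}\label{lem:Bochner}
	There is a universal constant $C$ such that
	\begin{gather}
		\cT+|E|+|R|\leq C|dQ|^2,\qquad |\Ric|\leq C\big(|\hat\nabla dQ|+|dQ|^2\big),\label{eq:pointwise}\\
		\square|dQ|^2\leq-|\hat\nabla dQ|^2-\tfrac1{16}|dQ|^4+C\cT|dQ|^2.\label{eq:Bochner}
	\end{gather}
\end{Lemma}
\begin{proof}
	We work at a point where $Q=\Id$.
	The first inequality follows from \eqref{eq:tau} and \eqref{eq:g}.
	Since $|\nabla\omega|\leq C|dQ|$, differentiating \eqref{eq:tau} gives $|\nabla\tau|\leq C(|\hat\nabla dQ|+|dQ|^2)$.
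	The same bound then holds for $\partial_t\omega=d\tau$, hence for $\partial_tg$, and hence for $\Ric=\frac12(E-\partial_tg)$.

	Equation \eqref{eq:Q} is the harmonic map flow with the extra term $q_{ab}:=\langle\tau_a,\tau_b\rangle-\frac13\cT Q_{ab}$.
	Let $G$ be the pullback of the target metric by $Q$, so that $\Tr G=|dQ|^2$.
	As the target is nonpositively curved, the Bochner formula gives
	\begin{equation*}
		\square|dQ|^2\leq-2|\hat\nabla dQ|^2-\langle E,G\rangle+2\langle\hat\nabla q,dQ\rangle.
	\end{equation*}
	By \eqref{eq:g}, $\langle E,G\rangle\geq\frac18|dQ|^4-\frac13\cT|dQ|^2$.
	Moreover $|\hat\nabla q|\leq C\cT^{1/2}(|\hat\nabla dQ|+|dQ|^2)$.
	Young's inequality now gives \eqref{eq:Bochner}.
\end{proof}

\begin{Lemma}\label{lem:good-time}
	For every $K\geq1$ there is $\delta(K)>0$ with the following property.
	Suppose $Q\leq K$ and $|dQ|\leq K$ at time $0$, and set $e:=\int_X\cT\mu|_{t=0}$.
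	Then the flow exists on $[0,\delta]$, and $|dQ|\leq2K$ there.
	Moreover, at some time $s\in[\delta/2,\delta]$,
	\begin{equation*}
		\int_X|dQ|^2\mu\leq C(K)e,\qquad \int_X|\Rm|^2\mu\leq32\pi^2\chi(X)+C(K)e.
	\end{equation*}
\end{Lemma}
\begin{proof}
	Lemma \ref{lem:Bochner} gives $\square|dQ|^2\leq C|dQ|^4$.
	The first assertion follows from the maximum principle and Theorem \ref{thm:FY}.
	On $[0,\delta]$ we then have
	\begin{equation*}
		\frac d{dt}\int_X|dQ|^2\mu\leq-\int_X|\hat\nabla dQ|^2\mu+C(K)\int_X|dQ|^2\mu.
	\end{equation*}
	By \eqref{eq:dQ-by-T} and Gronwall's inequality, there is $s\in[\delta/2,\delta]$ at which $\int_X(|dQ|^2+|\hat\nabla dQ|^2)\mu\leq C(K)e$.
	At that time $\int_X|\Ric|^2\mu\leq C(K)e$, by \eqref{eq:pointwise}.
	Finally, $32\pi^2\chi(X)=\int_X(|\Rm|^2-4|\Ric|^2+R^2)\mu$.
\end{proof}

The cohomology class enters through the following elementary fact.
\begin{Lemma}\label{lem:periods}
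	For every $m\in\Z$, the set $\{\omega(\sigma):\sigma\in H_2(X;\Z),\ \sigma\cdot\sigma=m\}$ meets each bounded subset of $\R^3$ in a finite set.
\end{Lemma}
\begin{proof}
	We have $b^+(X)=3$; this follows from \cite[Corollary 1.2]{Bau08}, as explained in \cite[\S1]{FY18}.
	So $H^2(X;\R)=H^+\oplus H^-$, where $H^+$ is spanned by the $[\omega_a]$ and its orthogonal complement $H^-$ is negative definite.
	Decompose the Poincar\'e dual of $\sigma$ as $\sigma^++\sigma^-$.
	A bound on $\omega(\sigma)$ bounds $\sigma^+$, and then $\sigma\cdot\sigma=m$ bounds $\sigma^-$.
	A bounded set contains only finitely many lattice points.
\end{proof}

In particular there is $p_0>0$, depending only on $[\omega]$, such that
\begin{equation}\label{eq:gap}
	\sigma\cdot\sigma=0\quad\Longrightarrow\quad \omega(\sigma)=0\ \text{ or }\ |\omega(\sigma)|\geq p_0.
\end{equation}

\section{Noncollapsed limits}\label{sec:limits}
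In this section and the next, we fix $X$, $\mathfrak c$ and $K$.
We consider a sequence of flows in the class $\mathfrak c$ whose initial data satisfy
\begin{equation}\label{eq:sequence}
	Q\leq K,\qquad |dQ|\leq K,\qquad \int_X\cT\mu\to0.
\end{equation}
Let $\omega^i$ be the slice of the $i$-th flow at the time $s_i\in[\delta/2,\delta]$ given by Lemma \ref{lem:good-time}.
Balls, distances and curvatures refer to these slices.
They satisfy
\begin{equation}\label{eq:slices}
	Q\leq K,\qquad|dQ|\leq2K,\qquad\int_X|dQ|^2\mu\to0,\qquad\int_X|\Rm|^2\mu\leq C.
\end{equation}
By \eqref{eq:pointwise}, there is $r_0(K)\in(0,1]$ such that $r_0^2\leq\delta/2$ and $\cT+|E|+|R|\leq r_0^{-2}$ on $X\times[0,\delta]$.
Thus Proposition \ref{prop:comparison} and Theorem \ref{thm:HY} apply to $\omega^i$ at all scales $r\leq r_0$.

\begin{Lemma}\label{lem:limit}
	Let $x_i\in X$ and $r_i\leq r_0$ satisfy $|B(x_i,r_i)|\geq\kappa r_i^4$ for some $\kappa>0$.
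	Suppose that
	\begin{equation}\label{eq:curvature-bound}
		\limsup_{i\to\infty}\ \sup_{B(x_i,Dr_i)}r_i^2|\Rm_M|<\infty\qquad\text{for every }D<\infty.
	\end{equation}
	Then a subsequence of $(X,r_i^{-2}\omega^i,x_i)$ converges to a complete hyperk\"ahler manifold $(Z,\omega_Z,z)$ with $\int_Z|\Rm|^2<\infty$, and $r_i^2|\Rm_M|$ converges to $|\Rm_Z|$.
	If $r_i\to0$, then $\omega_Z$ is exact.
\end{Lemma}
\begin{proof}
	Let $y\in B(x_i,Dr_i)$.
	Proposition \ref{prop:comparison} gives $|B(y,r_i/2)|\geq c(D)\kappa r_i^4$.
	The metric of $M$ is $g+Q_{ab}dt^adt^b$ and $Q\leq K$.
	So the $r_i$-ball in $M$ about a point over $y$ has volume at least $c(D,K)\kappa r_i^7$.
	Theorem \ref{thm:HY} then bounds all derivatives of $\Rm_M$ at scale $r_i$ on $B(x_i,Dr_i)$.
	By the description of $\Rm_M$ and $\nabla\omega$ in Appendix \ref{sec:prelim}, we inductively obtain bounds for all derivatives of $\Rm$, $Q$ and $\omega^i$.
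	The Cheeger--Gromov compactness theorem gives a complete smooth limit.

	The limit has $dQ=0$ by \eqref{eq:slices}: use the pointwise bound if $r_i\to0$, and the integral bound otherwise.
	So it is hyperk\"ahler.
	The components of $\Rm_M$ that involve derivatives of $Q$ tend to zero after rescaling.
	The $L^2$ curvature bound is scale invariant and passes to $Z$.

	Suppose $r_i\to0$, and let $\sigma\in H_2(Z;\Z)$.
	For large $i$, a cycle representing $\sigma$ defines a class $\sigma_i\in H_2(X;\Z)$ with
	\begin{equation*}
		\sigma_i\cdot\sigma_i=\sigma\cdot\sigma,\qquad \omega^i(\sigma_i)=r_i^2\big(\omega_Z(\sigma)+o(1)\big)\to0.
	\end{equation*}
	Lemma \ref{lem:periods} forces $\omega^i(\sigma_i)=0$ for large $i$.
	Hence $\omega_Z(\sigma)=0$.
\end{proof}

The curvature hypothesis is automatic.
This is a local form of the blow-up argument in \cite{FY18}.
\begin{Proposition}\label{prop:compactness}
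	Let $x_i\in X$ and $r_i\leq r_0$ satisfy $|B(x_i,r_i)|\geq\kappa r_i^4$ for some $\kappa>0$.
	Then \eqref{eq:curvature-bound} holds, and therefore so do the conclusions of Lemma \ref{lem:limit}.
\end{Proposition}
\begin{proof}
	Suppose \eqref{eq:curvature-bound} fails for some $D$.
	Let $H_i$ be the maximum of
	\begin{equation*}
		y\longmapsto|\Rm_M|^{1/2}(y)\,\big((D+1)r_i-d(x_i,y)\big),
	\end{equation*}
	attained at $y_i$.
	Along a subsequence $H_i\to\infty$.
	Set $\lambda_i:=|\Rm_M|^{-1/2}(y_i)$.
	Then $\lambda_i/r_i\to0$, and $|\Rm_M|\leq4\lambda_i^{-2}$ on $B(y_i,\frac12H_i\lambda_i)$.
	Proposition \ref{prop:comparison} gives $|B(y_i,s)|\geq c(D+1)\kappa s^4$ for all $s\leq r_i$.

	Apply Lemma \ref{lem:limit} to $(y_i,\lambda_i)$.
	The limit is a nonflat complete hyperk\"ahler manifold with Euclidean volume growth, finite $L^2$ curvature and an exact triple.
	This contradicts Theorem \ref{thm:ALE}.
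\end{proof}

\section{A moment map for collapsed slices}\label{sec:collapse}
The aim of this section is the following noncollapsing statement for the slices $\omega^i$.
\begin{Proposition}\label{prop:noncollapse}
	We have $\limsup_{i\to\infty}\sup_{x\in X}|B(x,r_0)|>0$.
\end{Proposition}

For the rest of the section, assume to the contrary that $\sup_x|B(x,r_0)|\to0$.
On each slice define the \emph{volume radius}
\begin{equation*}
	v(x):=\inf\{s>0:|B(x,s)|\leq s^4\}.
\end{equation*}
It is positive, because the unit ball of $\R^4$ has volume $\pi^2/2>1$.
We have $|B(x,s)|\geq s^4$ for $s\leq v(x)$, with equality at $s=v(x)$.
Our assumption implies
\begin{equation*}
	\bar v_i:=\sup_Xv\to0.
\end{equation*}
By Proposition \ref{prop:compactness}, for any points $x_i$ a subsequence of $(X,v(x_i)^{-2}\omega^i,x_i)$ converges.
We call the limit $(Z,\omega_Z,z)$ a \emph{model}.
It is complete and hyperk\"ahler, has finite $L^2$ curvature, and satisfies $|B(z,1)|=1$.
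Its triple is exact, so $Z$ is noncompact.

For every $D$ there is $C(D)$ such that, for large $i$,
\begin{equation}\label{eq:comparable}
	d(x,y)\leq Dv(x)\quad\Longrightarrow\quad C(D)^{-1}v(x)\leq v(y)\leq C(D)v(x).
\end{equation}
Indeed, a sequence violating the lower bound would contradict smooth convergence to a model.
If $v(y)\geq v(x)$, then $d(x,y)\leq Dv(y)$, so the upper bound follows from the lower one by exchanging $x$ and $y$.

\begin{Lemma}\label{lem:flat}
	Every flat model is isometric to $\R^3\times S^1$, where $S^1=\R/L\Z$ and $L\in(0,1)$ is a universal constant.
\end{Lemma}
\begin{proof}
	Write $Z=\R^4/\Pi$.
	The group $\Pi$ preserves the triple, so its linear parts lie in $\mathrm{SU}(2)$.
	A nontrivial element of $\mathrm{SU}(2)$ does not have $1$ as an eigenvalue, so an isometry with such a linear part has a fixed point.
	Hence $\Pi$ consists of translations.
	Two independent translations would give a torus with nonzero period, since a nonzero simple bivector has nonzero self-dual part.
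	This contradicts exactness.
	Finally, $|B(z,1)|=1$ shows that $\Pi$ is nontrivial and determines the length $L$ of its generator.
\end{proof}

\begin{Definition}
	A point $x$ of a slice $\omega^i$ is an \emph{$\varepsilon$-neck point} if there are a parallel triple $\omega_0$ on $\R^3\times S^1$, inducing the standard metric and having $Q\leq K$, and an embedding $\psi:B^3(\varepsilon^{-1})\times S^1\to X$, such that
	\begin{equation*}
		\psi(0,0)=x,\qquad \big\|v(x)^{-2}\psi^*\omega^i-\omega_0\big\|_{C^3}\leq\varepsilon.
	\end{equation*}
\end{Definition}

The next lemma is the key construction.
It concerns a single slice $\omega=\omega^i$.
\begin{Lemma}\label{lem:moment}
	There are $\varepsilon(K)>0$ and $C_0(K)<\infty$ with the following property.
	There exist an open set $\Omega\subset X$, a double cover $\pi:\tilde\Omega\to\Omega$ and a closed $\R^3$-valued $1$-form $\alpha$ on $\tilde\Omega$, of rank three everywhere, such that:
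	\begin{enumerate}
		\item\label{it:size} For every $\varepsilon$-neck point $x$, the ball $B(x,v(x))$ lies in $\Omega$ and $\pi$ is trivial over it. Over this ball, the three singular values of $\alpha$ lie in $[C_0^{-1}v(x),C_0v(x)]$.
		\item\label{it:periods} For every loop $c$ in $\tilde\Omega$, either $\int_c\alpha=0$ or $|\int_c\alpha|\geq p_0$.
	\end{enumerate}
\end{Lemma}
\begin{proof}
	Choose a chart $\psi$ for each $\varepsilon$-neck point $x$, with coordinates $(y,\theta)\in\R^3\times S^1$.
	When working in this chart we rescale so that $v(x)=1$.
	``Close'' means up to an error that tends to zero with $\varepsilon$, for fixed $K$.
	Set $U_x:=\psi(B^3(10)\times S^1)$ and $U:=\bigcup_xU_x$.

	\emph{Step 1: the form.}
	Let $p\in U_x$.
	In the universal cover of the chart, the exponential map is $C^1$-close to the Euclidean one on vectors of length at most $2L$.
	By the inverse function theorem, there are exactly two vectors $w\in T_pX$ with $0<|w|\leq\frac32L$ and $\exp_pw=p$.
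	They depend smoothly on $p$ and are $C^1$-close to $\pm L\partial_\theta$.
	They are the initial velocities of the shortest geodesic loop at $p$, traversed in its two directions.
	In particular they do not depend on the chart.
	The pairs $(p,w)$ form a double cover $\pi:\tilde U\to U$, which is trivial over each $U_x$.

	Define
	\begin{equation*}
		F:[0,1]\times\tilde U\to X,\quad F(s,p,w):=\exp_p(sw),\qquad
		\alpha:=\int_0^1\iota_{\partial_s}F^*\omega\,ds.
	\end{equation*}
	Since $F(0,\cdot)=F(1,\cdot)=\pi$ and $d\omega=0$, the homotopy formula gives $d\alpha=0$.
	Reversing the loop changes the sign of $\alpha$.
	If $c$ is a loop in $\tilde U$, then $F$ sweeps out a torus $\Sigma_c$ in $X$, and with a suitable orientation
	\begin{equation}\label{eq:flux}
		\int_c\alpha=\omega([\Sigma_c]).
	\end{equation}
	In the chart, $\alpha$ is $C^0$-close to $\pm L\,\iota_{\partial_\theta}\omega_0=\pm d(Ay)$, where $A$ is a constant matrix.
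	We have $AA^{\mathsf T}=L^2Q_{\omega_0}$, so $A$ and $A^{-1}$ are bounded in terms of $K$.
	Undoing the rescaling gives the bounds on singular values in (\ref{it:size}), over all of $U_x$.

	\emph{Step 2: a circle fibration.}
	If $c$ lies over $U_x$, then $\Sigma_c$ lies in $\psi(B^3(12)\times S^1)$, whose second homology vanishes.
	By \eqref{eq:flux}, $\alpha$ is exact on both sheets over $U_x$.
	So $\alpha=\pm d(Ay')$ for a function $y':U_x\to\R^3$ with $y'(x)=0$, and $y'$ is $C^1$-close to $y$.
	Hence $(y',\theta)$ maps $\Omega_x:=\{p\in U_x:|y'(p)|<5\}$ diffeomorphically onto $B^3(5)\times S^1$, and $B(x,v(x))\subset\Omega_x$.

	The line field $\ker\alpha$ descends to $U$.
	Its leaves through points of $\Omega_x$ are the circles $\{y'=\text{const}\}$.
	Therefore $\Omega:=\bigcup_x\Omega_x$ is a smooth circle bundle over a $3$-manifold $Y$, whose fibers are these leaves.
	(The space $Y$ is Hausdorff, since the leaves are compact and have arbitrarily small saturated neighborhoods.)
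	Set $\tilde\Omega:=\pi^{-1}(\Omega)$.
	This proves (\ref{it:size}).

	\emph{Step 3: the periods.}
	A point $(p,w)\in\tilde\Omega$ orients the leaf through $p$.
	Parametrize this leaf on $[0,1]$ with constant speed, starting at $p$.
	It is then $C^0$-close to the loop $F(\cdot,p,w)$.
	Join corresponding points by the unique short geodesics.
	This shows that, for a loop $c$ in $\tilde\Omega$, the torus $\Sigma_c$ is homotopic to the torus swept out by the leaves through $c$.
	The latter lies over the projection of $c$ to $Y$.

	Since $\dim Y=3$, we can perturb $c$ to a loop $c'$ whose projection is disjoint from that of $c$.
	The two tori swept out by leaves are then disjoint and homologous in $X$.
	Hence $[\Sigma_c]\cdot[\Sigma_c]=0$, and (\ref{it:periods}) follows from \eqref{eq:flux} and \eqref{eq:gap}.
\end{proof}

We fix this $\varepsilon$ and speak simply of neck points.
All other points lie in finitely many bubbles.
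\begin{Lemma}\label{lem:bubbles}
	After passing to a subsequence, there are $N\geq0$, $\rho<\infty$ and points $p_i^1,\dots,p_i^N$ with the following properties, where $v_i^j:=v(p_i^j)$.
	\begin{enumerate}
		\item $d(p_i^j,p_i^k)/(v_i^j+v_i^k)\to\infty$ for $j\neq k$, and $v_i^1\geq v_i^j$ for all $j$.
		\item Each sequence $(X,(v_i^j)^{-2}\omega^i,p_i^j)$ converges to a nonflat model $(Z_j,z_j)$.
		\item Every point of the compact set $W_i:=X\setminus\bigcup_jB(p_i^j,\rho v_i^j)$ is a neck point.
	\end{enumerate}
\end{Lemma}
\begin{proof}
	By Lemma \ref{lem:flat}, a model obtained from non-neck points is nonflat.
	Hence there is $\eta>0$ such that, for large $i$, every non-neck point $x$ satisfies
	\begin{equation*}
		\int_{B(x,v(x)/\eta)}|\Rm|^2\mu\geq\eta.
	\end{equation*}
	Consider $N$ sequences of non-neck points, defined along a common subsequence, which are separated as in (1).
	The corresponding balls are eventually disjoint, so \eqref{eq:slices} bounds $N$.
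	Take $N$ maximal among all subsequences.
	After relabeling and passing to a further subsequence, (1) and (2) hold.

	Suppose no $\rho$ satisfies (3) for all large $i$.
	Then along a subsequence there are non-neck points $q_i$ with $d(q_i,p_i^j)/v_i^j\to\infty$ for every $j$.
	By \eqref{eq:comparable}, also $d(q_i,p_i^j)/v(q_i)\to\infty$.
	This contradicts the maximality of $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noncollapse}]
	We keep the assumption that the slices collapse, and take $i$ large.
	Let $q_i\in W_i$ be a point, to be chosen in Step 3.
	Apply Lemma \ref{lem:moment} to $\omega^i$, and let $O_i$ be a component of $\tilde\Omega$ that contains a lift of $q_i$.
	The periods of $\alpha$ on $O_i$ form a subgroup $\Gamma_i\subset\R^3$ whose nonzero elements have norm at least $p_0$.
	Integrating $\alpha$ gives a submersion
	\begin{equation*}
		\Phi_i:O_i\to\R^3/\Gamma_i.
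	\end{equation*}
	The target is a flat manifold with injectivity radius at least $p_0/2$.
	The set $O_i\cap\pi^{-1}(W_i)$ is compact; let $S_i$ be its image under $\Phi_i$.
	By Lemma \ref{lem:moment}(\ref{it:size}), if $x\in W_i$, then
	\begin{equation}\label{eq:small-image}
		\Phi_i\big(O_i\cap\pi^{-1}B(x,v(x))\big)\ \text{ lies in two balls of radius }C_0v(x)^2.
	\end{equation}

	\emph{Step 1: $S_i$ has small measure.}
	By the Vitali covering lemma, $W_i$ is covered by balls $B(x_k,v(x_k))$, with $x_k\in W_i$, such that the balls $B(x_k,v(x_k)/5)$ are disjoint.
	The latter have volume at least $(v(x_k)/5)^4$.
	So $\sum_kv(x_k)^4\leq5^4V$ by \eqref{eq:volume}, and \eqref{eq:small-image} gives
	\begin{equation}\label{eq:small-measure}
		|S_i|\leq C\sum_kv(x_k)^6\leq C\,\bar v_i^{\,2}\,V\to0.
	\end{equation}

	\emph{Step 2: the boundary of $S_i$ is small.}
	Since $\Phi_i$ is open, $\partial S_i$ lies in $\Phi_i(O_i\cap\pi^{-1}(\partial W_i))$.
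	If $N=0$, this set is empty.
	Then $S_i=\R^3/\Gamma_i$ for any choice of $q_i$, which contradicts \eqref{eq:small-measure}.
	So $N\geq1$.

	The set $\partial W_i\subset W_i$ lies in the spheres $\partial B(p_i^j,\rho v_i^j)$.
	By \eqref{eq:comparable} and the convergence to the $Z_j$, it is covered by a bounded number of balls $B(x,v(x))$ with $x\in W_i$ and $v(x)\leq Cv_i^1$.
	By \eqref{eq:small-image}, $\partial S_i$ is covered by a bounded number of balls of radius $C(v_i^1)^2$.
	Merge any two of these balls that meet into a larger one, and repeat.
	We obtain a finite union $P_i$ of disjoint closed balls, with radii tending to zero, such that
	\begin{equation*}
		\partial S_i\subset P_i,\qquad |P_i|\leq C_1(v_i^1)^6.
	\end{equation*}
	The constant $C_1$ depends neither on $i$ nor on the choice of $q_i$.

	\emph{Step 3: $S_i$ is not contained in $P_i$.}
	Let $D>10\rho$ be large, and choose $q\in Z_1$ with $d(q,z_1)=D$.
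	By \eqref{eq:end}, we have $|B(y,s)|\geq2s^4$ for all $y\in B(q,D/2)$ and $s\leq D^{-1/2}$.
	Let $q_i\in X$ converge to $q$, and set $B_i:=B(q_i,\frac13Dv_i^1)$.
	For large $i$, Lemma \ref{lem:bubbles}(1) gives $B_i\subset W_i$, and smooth convergence gives $v\geq D^{-1/2}v_i^1$ on $B_i$.

	Over $B_i$, the differential $d\Phi_i=\alpha$ therefore has a right inverse of norm at most $C_0D^{1/2}/v_i^1$.
	Starting at the lift of $q_i$, lift straight segments orthogonally to $\ker\alpha$.
	A segment of length less than $D^{1/2}(v_i^1)^2/(3C_0)$ has a complete lift, which stays over $B_i$.
	So $S_i$ contains a ball of that radius.
	This radius is less than $p_0/2$ for large $i$, and therefore
	\begin{equation*}
		|S_i|\geq c(K)D^{3/2}(v_i^1)^6.
	\end{equation*}
	Fix $D$ with $c(K)D^{3/2}>C_1$.
	Then $S_i\not\subset P_i$ for large $i$.

	\emph{Step 4: conclusion.}
	The complement of $P_i$ in $\R^3/\Gamma_i$ is connected, because $P_i$ is a finite union of disjoint embedded closed balls.
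	This complement meets $S_i$ but not $\partial S_i$, so it is contained in $S_i$.
	Hence $|S_i|\geq\frac43\pi(p_0/2)^3-C_1(v_i^1)^6$, which contradicts \eqref{eq:small-measure}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:gap}]
	Suppose the theorem fails.
	Then there is a sequence of flows satisfying \eqref{eq:sequence}, none of which exists for all time and converges to a hyperk\"ahler triple.
	By Proposition \ref{prop:noncollapse}, along a subsequence there are points $x_i$ with $|B(x_i,r_0)|\geq\kappa r_0^4$, for some $\kappa>0$.
	By Proposition \ref{prop:compactness}, we may assume that $(X,\omega^i,x_i)$ converges to a complete hyperk\"ahler manifold $(Z,\omega_Z)$.
	Its volume is at most $V$.
	A complete noncompact manifold with $\Ric\geq0$ has infinite volume \cite{Yau76}, so $Z$ is compact.
	Thus there are diffeomorphisms $\psi_i:Z\to X$ with $\psi_i^*\omega^i\to\omega_Z$ in $C^\infty$.

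	For $\sigma\in H_2(Z;\Z)$, the classes $(\psi_i)_*\sigma$ have fixed self-intersection, and their periods converge to $\omega_Z(\sigma)$.
	By Lemma \ref{lem:periods}, these periods are eventually constant.
	Applying this to finitely many generators gives $[\psi_i^*\omega^i]=[\omega_Z]$ for large $i$.

	So the $G_2$-structure of $\psi_i^*\omega^i$ is cohomologous and $C^\infty$-close to the torsion-free structure of $\omega_Z$.
	By Theorem \ref{thm:LW}, its Laplacian flow exists for all time and converges to a torsion-free structure.
	The limit again comes from a hypersymplectic triple.
	This triple has $\cT=0$, so it is hyperk\"ahler by \eqref{eq:dQ-by-T}.
	Hence the $i$-th flow converges to a hyperk\"ahler triple, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
	Suppose $\max_X|dQ|\leq K$ at times $t_i\to T$.
	By Lemma \ref{lem:Q}, after increasing $K$ we have $Q\leq K$ at all times.
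	By Lemma \ref{lem:good-time}, the flow exists on $[t_i,t_i+\delta]$, with $|dQ|\leq2K$ there.
	In particular $T=\infty$.
	By \eqref{eq:volume}, there are times $t_i'\in[t_i,t_i+\delta]$ along which $\int_X\cT\mu\to0$.
	For large $i$, Theorem \ref{thm:gap} applies to $\omega(t_i')$, with $2K$ in place of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
	The maximum principle applied to \eqref{eq:Bochner} gives
	\begin{equation*}
		|dQ|^2\leq\max\Big\{\max_X|dQ|^2(\cdot,0),\ 16C\sup\cT\Big\}\qquad\text{on }X\times[0,T).
	\end{equation*}
	This excludes the second alternative of Theorem \ref{thm:dichotomy}.
\end{proof}

\appendix
\section{Preliminaries}\label{sec:prelim}
\subsection*{The hypersymplectic flow}
The following identities are from \cite[\S\S2--4]{FY18}.
Here $G$ is the pullback by $Q$ of the metric on positive matrices.
\begin{gather}
	\tau_a=*\big((dQ\,Q^{-1})_{ab}\wedge\omega_b\big),\label{eq:tau}\\
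	\partial_tQ_{ab}=\Delta Q_{ab}-Q^{cd}\langle dQ_{ac},dQ_{db}\rangle+\langle\tau_a,\tau_b\rangle-\tfrac13\cT Q_{ab},\label{eq:Q}\\
	E=\tfrac12G+Q^{ab}\tau_a\otimes\tau_b-\tfrac13\cT g,\qquad
	R=\tfrac14|dQ|^2-\tfrac12\cT,\qquad \partial_t\mu=\tfrac13\cT\mu.\label{eq:g}
\end{gather}
The tensor $\nabla\omega$ is a universal smooth function of $\omega$ and $dQ$, linear in $dQ$.
The metric of $M$ is $g+Q_{ab}dt^adt^b$.
The components of $\Rm_M$ tangent to $X$ are those of $\Rm$.
The others are universal linear combinations of $\hat\nabla dQ$ and of terms quadratic in $dQ$.

\begin{Theorem}[\cite{FY18}]\label{thm:FY}
	A hypersymplectic flow on a closed $4$-manifold, defined on a finite interval $[0,T)$ on which $\cT$ is bounded, extends beyond $T$.
\end{Theorem}

\begin{Theorem}[\cite{LW19}]\label{thm:LW}
	Let $\bar\varphi$ be a torsion-free $G_2$-structure on a closed $7$-manifold.
	The Laplacian flow starting from any closed $G_2$-structure that is cohomologous and sufficiently $C^\infty$-close to $\bar\varphi$ exists for all time and converges smoothly to a torsion-free $G_2$-structure.
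\end{Theorem}

\subsection*{Entropy estimates}
We use backward pseudolocality in the following form.
\begin{Theorem}[{\cite[Corollary 1.2]{HY26b}}]\label{thm:HY}
	Let $\varphi(t)$, $t\in[t_0-r^2,t_0]$, be a Laplacian flow on a closed $7$-manifold with $|T_\varphi|^2\leq\Lambda r^{-2}$.
	Suppose that at time $t_0$ we have $|B(x,r)|\geq\beta r^7$, and $|\Rm|\leq(\beta r)^{-2}$ on $B(x,r)$.
	Then at that time $|\nabla^k\Rm|\leq C_k(\Lambda,\beta)r^{-2-k}$ on $B(x,r/2)$, for every $k\geq0$.
\end{Theorem}

The next statement replaces Bishop--Gromov comparison.
It follows from He--Yan's extension \cite{HY26a} of Bamler's volume estimates \cite{Bam20}.
\begin{Proposition}\label{prop:comparison}
	Let $g(t)$, $t\in[t_0-r_0^2,t_0]$, be a smooth family of metrics on a closed $4$-manifold with $|E|+|R|\leq r_0^{-2}$.
	If $s\leq r\leq r_0$ and $d(x,y)\leq Dr$ at time $t_0$, then at that time
	\begin{equation*}
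		s^{-4}|B(y,s)|\geq c(D)\,r^{-4}|B(x,r)|.
	\end{equation*}
\end{Proposition}
\begin{proof}
	Rescale so that $r_0=1$.
	Let $d\nu=(4\pi u)^{-2}e^{-f}dV$ be the conjugate heat kernel measure based at $(y,t_0)$, where $u=t_0-t$.
	Set
	\begin{equation*}
		\mathcal N(u):=\int f\,d\nu-2,\qquad \mathcal W(u):=\int\big(u(|\nabla f|^2+R)+f-4\big)\,d\nu.
	\end{equation*}
	The no local collapsing and no local inflating theorems of \cite{HY26a}, as stated in \cite[Appendix A]{HY26b}, give
	\begin{equation*}
		|B(y,s)|\geq c\,e^{\mathcal N(s^2)}s^4,\qquad |B(y,(D+1)r)|\leq C(D)\,e^{\mathcal N(r^2)}r^4.
	\end{equation*}
	Since $B(x,r)\subset B(y,(D+1)r)$, it suffices to show that $\mathcal N'\leq C$ on $(0,1]$.

	A direct computation gives $h:=(u\mathcal N)'=\mathcal W-\frac u2\int\Tr E\,d\nu$.
	Chen's form of Perelman's formula \cite[(3.7)]{Che18} gives $\mathcal W'\leq\frac u8\int|E|^2d\nu$.
	Hence $h(u)\leq h(u')+Cu$ for $0<u'\leq u\leq1$.
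	As $u\mathcal N(u)\to0$ when $u\to0$, we conclude that
	\begin{equation*}
		u^2\mathcal N'(u)=\int_0^u\big(h(u)-h(u')\big)\,du'\leq Cu^2.\qedhere
	\end{equation*}
\end{proof}

\subsection*{Gravitational instantons}
Let $(Z,z)$ be a complete, noncompact, nonflat hyperk\"ahler $4$-manifold with $\int_Z|\Rm|^2<\infty$.

\begin{Theorem}[\cite{BKN89,Kro89}]\label{thm:ALE}
	If $Z$ has Euclidean volume growth, then it is ALE, and it contains a class of self-intersection $-2$ on which the triple has nonzero period.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.2]{SZ24}}]\label{thm:SZ}
	The metric of $Z$ is asymptotic to a model end of type ALE, ALF, ALG, ALG$^*$, ALH or ALH$^*$.
\end{Theorem}

The model ends have bounded curvature.
At distance $r$, their injectivity radius is comparable to $r$ for ALE, to $1$ for ALF, ALG and ALH, to $(\log r)^{-1/2}$ for ALG$^*$, and to $r^{-1/3}$ for ALH$^*$.
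In every case it is much larger than $r^{-1/2}$, so balls of radius $O(r^{-1/2})$ have almost Euclidean volume.
We use only the following consequence: if $r=d(y,z)$ is sufficiently large, then
\begin{equation}\label{eq:end}
	|B(y,s)|\geq2s^4\qquad\text{for all }s\leq2r^{-1/2}.
\end{equation}

\end{document}
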